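\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem*{thmmain}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\avg}{\operatorname{avg}}

\begin{document}
\title[Worn stones and Bloore's flow]{Worn stones and Bloore's flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every non-constant speed $\sum c_k\sigma_k$ with $c_k\geq0$ contracts every smooth, strictly convex, closed hypersurface to a round point, in all dimensions $n\geq 2$ and without pinching. Under Bloore's abrasion flow the same holds for an arbitrary convex body. In contrast, we show that a long stone abraded by copies of itself becomes infinitely elongated.
\end{abstract}
\maketitle

\section{Introduction}
Firey \cite{Fi} asked whether a convex stone that is worn by random collisions with a plane must become round. His model is the Gauss curvature flow, and the answer is yes. It was given by Andrews \cite{An} for surfaces, and by Guan and Ni \cite{GN} together with Brendle, Choi and Daskalopoulos \cite{BCD} in all dimensions. Real stones collide with other stones, and in 1977 Bloore \cite{Bl} derived the law of wear for abraders of finite size. In $\mathbb{R}^3$ the inward speed is
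\begin{equation}\label{e:bloore}
1+b(\kappa_1+\kappa_2)+c\,\kappa_1\kappa_2,
\end{equation}
where $2b$ is the mean width and $4\pi c$ is the surface area of the abrader (see also \cite{DG}). In $\mathbb{R}^{n+1}$ the corresponding speed is a positive combination of all the elementary symmetric functions $\sigma_0,\dots,\sigma_n$ of the principal curvatures. Convergence to a round point is known for each of $\sigma_1,\dots,\sigma_n$ separately: Huisken \cite{Hu} treated $\sigma_1$, and recently Luo, Wei, Zhang and Zhou \cite{LWZZ} treated $\sigma_k$, $2\leq k\leq n-1$, by an entropy method. For non-homogeneous speeds, general results such as \cite{Mc} assume that the initial curvatures are pinched. To our knowledge, Firey's question for Bloore's flow has remained open.

In this paper we answer it for every speed $\sum c_k\sigma_k$ with non-negative coefficients, other than a constant. By Hadwiger's theorem, these flows are exactly the $L^2$ gradient flows of the continuous, increasing, motion invariant valuations, with the volume excluded. We show that every smooth, strictly convex body shrinks to a round point. If $c_1>0$, as in Bloore's law, the initial body may be any convex body, for instance a polyhedron. As for the Gauss curvature flow, the central task is to bound the curvature of the normalized solution from below. Ivaki \cite{Iv} obtained that bound for the Gauss curvature flow without a Harnack inequality, with a view to flows for which fewer tools are available. We do not use a differential Harnack inequality either. When $c_n=0$, our main tool is a sharp integral quantity that is exactly monotone in spite of the lack of homogeneity. When $c_n>0$, we show that Firey's entropy is monotone up to a summable error, and we then rely on \cite{GN,BCD}.

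In the last section we let the abraders wear together with the stone, so that $b$ and $c$ in (\ref{e:bloore}) are those of the stone itself. In the finite-dimensional approximation of Domokos and Gibbons \cite{DG}, collisions alone produce no attractor other than the sphere. We prove that the partial differential equation behaves differently: the ratio of length to width of a sufficiently long ellipsoid tends to infinity.

\section{Background material}
We work in $\mathbb{R}^{n+1}$, $n\geq2$. A convex body is a compact convex set with interior points. We call it smooth and strictly convex if its boundary is smooth and has positive principal curvatures $\kappa_1,\dots,\kappa_n$. We write $r_i=1/\kappa_i$, and we denote by $A$, $H=\sigma_1$, $\mathcal{K}=\sigma_n$, $\nu$ and $d\mu$ the Weingarten map, the mean curvature, the Gauss curvature, the outer normal and the area element. We put $\sigma_0=1$ and $\sigma_{n+1}=0$. The mean value over $\mathbb{S}^n$ is denoted by $\avg$.

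After a rescaling of time, our speeds have the form
\begin{equation}\label{e:speed}
F=\sum_{k=0}^m c_k\sigma_k(\kappa),\qquad 1\leq m\leq n,\quad c_k\geq0,\quad c_m=1.
\end{equation}
A family $K_t$ of smooth, strictly convex bodies solves the flow if the boundaries have parameterizations $X$ with
\begin{equation}\label{e:flow}
\partial_tX=-F\nu.
\end{equation}
The maximal time interval is $[0,T)$, and $\tau=T-t$. Comparison with spheres gives $T<\infty$.

The support function $h(z,t)$, $z\in\mathbb{S}^n$, satisfies $\partial_th=-F$, and the $r_i$ are the eigenvalues of $\mathfrak r=\bar\nabla^2h+h\bar g$. We have $\sigma_k(\kappa)=(\sigma_{n-k}/\sigma_n)(\mathfrak r)$, and $(\sigma_n/\sigma_{n-k})^{1/k}$ is concave. Hence $-F$ is an increasing, concave function of $\mathfrak r$. By the estimates of Krylov \cite{Kr} and Schauder, \emph{positive upper and lower bounds for the $\kappa_i$ on an open subset of $\mathbb{S}^n\times\mathbb{R}$ give interior bounds for all derivatives of $h$}. We refer to this as the regularity estimate.

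Let $\dot F^i=\partial F/\partial\kappa_i>0$. On $\partial K_t$ we use
\[\Box=\dot F^{ij}\nabla_i\nabla_j,\qquad \langle\nabla f,\nabla g\rangle_F=\dot F^{ij}\nabla_if\nabla_jg,\qquad |\nabla f|_F^2=\langle\nabla f,\nabla f\rangle_F.\]
The Newton tensors are divergence free, so $\int f\Box g\,d\mu=-\int\langle\nabla f,\nabla g\rangle_F\,d\mu$. Put
\[P=\sum_i\dot F^i\kappa_i,\qquad Q=\sum_i\dot F^i\kappa_i^2,\qquad B=\sum_ir_i,\qquad Z=FB.\]
Then
\begin{equation}\label{e:PQ}
P=\sum_kkc_k\sigma_k\in[F-c_0,mF],\qquad Q=FH-\sum_k(k+1)c_k\sigma_{k+1}.
\end{equation}
The numbers $\dot F^i\kappa_i$ are ordered in the same way as the $\kappa_i$. Chebyshev's inequality therefore gives $Q\geq PH/n$. Consequently
\begin{equation}\label{e:Qlower}
QB\geq nP,\qquad\text{and}\qquad Q\geq C^{-1}F^{1+\frac1m}\quad\text{whenever } F\geq C.
\end{equation}
Here and below, $C$ denotes positive constants that are independent of time.

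Let $v(K)$ be the volume of $K$ divided by that of the unit ball. Firey's entropy is
\[\mathcal{F}(K)=\sup_{x\in K}\avg\log\big(h_K(z)-\langle x,z\rangle\big)-\frac{1}{n+1}\log v(K).\]
It is invariant under translations and dilations. Its first term is monotone under inclusion, so $\mathcal F$ is continuous on convex bodies. We will use three known results.
\begin{description}
\item[a] $\mathcal{F}\geq0$, with equality only for balls. The supremum is attained at a single point, the entropy point, which is interior to $K$ (Guan and Ni \cite{GN}).
\item[b] A smooth, strictly convex body with $\mathcal{K}=h$ is the unit ball (Brendle, Choi and Daskalopoulos \cite{BCD}).
\item[c] A closed, convex, ancient solution of the mean curvature flow with $\max_i\kappa_i\leq C\min_i\kappa_i$ at all points and times is a shrinking sphere (Huisken and Sinestrari \cite{HS}).
\end{description}

\section{Evolution equations and first estimates}
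We calculate in an orthonormal principal frame and write $A_{ijk}=\nabla_kA_{ij}$. This tensor is totally symmetric.

\begin{lemma}\label{lem:evol}
Under flow (\ref{e:flow}), with $h=\langle X-x,\nu\rangle$ for a fixed point $x$, we have $\partial_td\mu=-FH\,d\mu$ and
\begin{align}
(\partial_t-\Box)F&=QF,\qquad (\partial_t-\Box)h=Qh-F-P,\label{e:evF}\\
(\partial_t-\Box)B&=-G-QB+n(P-F),\label{e:evB}
\end{align}
where
\[G=\sum_kr_k^2\Big(\ddot F(\nabla_kA,\nabla_kA)+2\sum_{i,j}\dot F^ir_jA_{ijk}^2\Big).\]
\end{lemma}
\begin{proof}
The equations for $d\mu$, $F$ and $h$ are standard. So is the following consequence of Simons' identity:
\[(\partial_t-\Box)A^i_j=\ddot F(\nabla^iA,\nabla_jA)+QA^i_j+(F-P)(A^2)^i_j.\]
Now (\ref{e:evB}) follows from the chain rule for $B=\operatorname{tr}A^{-1}$.
\end{proof}

It is convenient to express $G$ in probabilistic terms. At a given point, let $I$ be a random subset of $\{1,\dots,n\}$ that takes the value $I_0$ with probability $c_{|I_0|}\prod_{i\in I_0}\kappa_i/F$, where $c_k=0$ for $k>m$. For $i\neq j$ put
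\[w_i=\mathbb{P}(i\in I),\qquad w_{ij}=\mathbb{P}(i,j\in I),\qquad u_{ij}=\mathbb{P}(i\in I,\ j\notin I).\]
Then
\[\dot F^i=Fw_ir_i,\qquad \ddot F(M,M)=F\sum_{i\neq j}w_{ij}r_ir_j(M_{ii}M_{jj}-M_{ij}^2).\]
Set $\xi_{ik}=r_iA_{iik}$ and $Y_k=\sum_{i\in I}\xi_{ik}$, so that
\begin{equation}\label{e:grads}
\nabla_k\log F=\mathbb{E}Y_k,\qquad \nabla_kB=-\sum_jr_j\xi_{jk}.
\end{equation}
The $k$-th bracket in $G$, divided by $F$, equals
\[\mathbb{E}Y_k^2+\sum_iw_i\xi_{ik}^2+2\sum_{i<j}(w_i+w_j-w_{ij})r_ir_jA_{ijk}^2.\]
Regrouping the terms of the last sum in which an index is repeated, we obtain
\begin{equation}\label{e:G}
\frac GF=G_0+\sum_kr_k\Big\{r_k\Big(\mathbb{E}Y_k^2+\sum_iw_i\xi_{ik}^2\Big)+2\sum_{j\neq k}r_j(w_k+u_{jk})\xi_{jk}^2\Big\}.
\end{equation}
Here $G_0$ is a sum of positive multiples of all the $A_{ijk}^2$ with three distinct indices. In particular, $G$ is a positive definite quadratic form in $\nabla A$.

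\begin{lemma}\label{lem:super}
We have $(\partial_t-\Box)B^{-1/n}\geq0$. In particular, $\max B$ is non-increasing.
\end{lemma}
\begin{proof}
If $k\in I$, then $\xi_{kk}=Y_k-\sum_{i\in I\setminus\{k\}}\xi_{ik}$. The Cauchy--Schwarz inequality gives
\[\mathbb{E}Y_k^2+\sum_{i\neq k}w_i\xi_{ik}^2\geq\frac1nw_k\xi_{kk}^2.\]
By (\ref{e:G}) and (\ref{e:grads}),
\[G\geq\Big(1+\frac1n\Big)\sum_k\dot F^k\sum_jr_j\xi_{jk}^2\geq\Big(1+\frac1n\Big)\frac{|\nabla B|_F^2}{B}.\]
The claim follows from (\ref{e:evB}) and (\ref{e:Qlower}).
\end{proof}

We write $D(t)$ for the diameter and $\rho(t)$ for the inradius of $K_t$.

\begin{lemma}\label{lem:basic}
For $0\leq t_0<t<T$ we have
\begin{align}
F(\cdot,t)&\leq C\frac{D(t_0)}{\rho(t)}\Big(1+\rho(t)^{-m}+(t-t_0)^{-\frac m{m+1}}\Big),\label{e:upper}\\
F(z,t)&\geq\frac{h(z,t_0)-h(z,t)}{(m+1)(t-t_0)},\label{e:lower}
\end{align}
where $C$ depends only on $n$ and the $c_k$. Moreover, $K_t$ shrinks to a point as $t\to T$, and
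\begin{equation}\label{e:crude}
D^2\leq C'\rho\leq C''\tau^{\frac1{m+1}}
\end{equation}
with constants that also depend on $K_0$.
\end{lemma}
\begin{proof}
Let $\delta=\rho(t)/2$ and measure $h$ from an incenter of $K_t$. Then $h\geq2\delta$ on $[t_0,t]$. Consider $\psi=F/(h-\delta)$, and note that $F\geq\delta\psi$. At a spatial maximum where $\psi\geq C(\delta^{-1}+\delta^{-m-1})$, equations (\ref{e:evF}) and (\ref{e:Qlower}) give
\[\partial_t\psi\leq\psi^2\Big(m+1-\frac{\delta Q}{F}\Big)\leq-C^{-1}\delta^{1+\frac1m}\psi^{2+\frac1m}.\]
Integration yields (\ref{e:upper}).

Next, measure $h$ from any $x\in K_{t_0}$. The function $J=h+(m+1)(t-t_0)F$ is non-negative at time $t_0$ and satisfies $(\partial_t-\Box)J\geq QJ$. So it stays non-negative. Choosing $x$ to maximize $\langle x,z\rangle$ gives (\ref{e:lower}).

By Lemma \ref{lem:super}, $r_i\leq\Lambda:=\max B(\cdot,0)$. Suppose that $\rho$ did not tend to zero. Then $F$ would be bounded. Since $F\geq\kappa_{\max}\kappa_{\min}^{m-1}$, the curvatures would be bounded above and below, and the regularity estimate would extend the flow beyond $T$. Thus $\rho\to0$.

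By Blaschke's rolling theorem, $K_t$ lies in each ball of radius $\Lambda$ that is tangent to it with the same outer normal. Hence the midpoint of a diameter has distance at least $D^2/(8\Lambda)$ from $\partial K_t$. This is the first inequality in (\ref{e:crude}). The second holds because an inscribed ball vanishes no later than $T$, and the lifetime of a ball of bounded radius $R$ is comparable to $R^{m+1}$.
\end{proof}

\begin{lemma}\label{lem:rough}
Suppose $c_1>0$, and let $K_0$ be any convex body. Then there is a unique maximal solution $K_t$, smooth and strictly convex for $t>0$, that tends to $K_0$ in the Hausdorff distance as $t\to0$.
\end{lemma}
\begin{proof}
Approximate $K_0$ by smooth, strictly convex bodies. The corresponding solutions contain a common ball on a common interval $[0,t_1]$. Fix a small $\delta>0$. By (\ref{e:upper}), $H\leq F/c_1$ is uniformly bounded on $[\delta,t_1]$, and therefore $c_1\leq\dot F^i\leq C$. Write the hypersurfaces as radial graphs over $\mathbb{S}^n$. In these coordinates $\partial_t-\Box$ is uniformly parabolic and has bounded coefficients.

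We have $\int\mathcal{K}\,d\mu=|\mathbb{S}^n|$ and $\mathcal{K}\leq C\min\{1,1/B\}$. So at each time in $[\delta,t_1]$, $B\leq C$ on a set of area at least $1/C$. Apply the weak Harnack inequality of Krylov and Safonov \cite{KS} to the supersolution $B^{-1/n}$. It gives a uniform bound for $B$ at time $2\delta$, and this bound persists by Lemma \ref{lem:super}.

By the regularity estimate, a subsequence converges to a smooth, strictly convex solution on $(0,t_1)$. It lies in $K_0$, and comparison with interior balls shows that it tends to $K_0$ as $t\to0$. If $K_t'$ is another such solution, then $K_\delta\subset\operatorname{int}K_0$, so $K_\delta\subset K'_{\delta'}$ for all small $\delta'$. The comparison principle gives $K_t\subset K'_t$, and the reverse inclusion follows by symmetry.
\end{proof}

\section{A monotone integral}
In this section $m\leq n-1$. By Lemma \ref{lem:evol},
\begin{equation}\label{e:evZ}
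\partial_tZ-\Box Z-2\langle\nabla\log F,\nabla Z\rangle_F=-\mathcal{G}+nF(P-F),
\end{equation}
where
\[\mathcal{G}=F\big(G+4\langle\nabla\log F,\nabla B\rangle_F+2B|\nabla\log F|_F^2\big).\]
The next lemma is the key estimate. It holds on the whole positive cone.

\begin{lemma}\label{lem:key}
If $m\leq n-1$, then $\mathcal{G}\geq|\nabla Z|_F^2/Z$, and $\mathcal{G}$ is a positive definite quadratic form in $\nabla A$.
\end{lemma}
\begin{proof}
For a fixed $k$, abbreviate $y=\mathbb{E}Y_k$, $\xi_j=\xi_{jk}$ and $d_j=\xi_j-y$. Then $\nabla_kZ=-F\sum_jr_jd_j$. In (\ref{e:G}) write $\mathbb{E}Y_k^2=y^2+\operatorname{Var}Y_k$, and drop $G_0$ and the terms $w_i\xi_{ik}^2$ with $i\neq k$. This gives
\[\mathcal{G}-\frac{|\nabla Z|_F^2}{Z}\geq F^2\sum_kr_k\Phi_k,\]
where
\begin{align*}
\Phi_k={}&r_k\big(y^2+\operatorname{Var}Y_k+w_k(\xi_k^2-4y\xi_k+2y^2)\big)\\
&+2\sum_{j\neq k}r_j\big(w_kd_j^2+u_{jk}\xi_j^2\big)-\frac{w_k}{B}\Big(\sum_jr_jd_j\Big)^2.
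\end{align*}
We claim that $\Phi_k\geq0$, with strict inequality if $y\neq0$.

To prove this, freeze the numbers $y,\xi_j,r_j$, forget the relation $y=\mathbb{E}Y_k$, and regard $\Phi_k$ as a function of the law of $I$. It is concave, because the variance is concave and $w_k,u_{jk}$ are linear. For $l\leq n-1$,
\[\sigma_l(\kappa)=\frac1{n-l}\sum_{|J|=l+1}\Big(\prod_{i\in J}\kappa_i\Big)\sum_{j\in J}r_j.\]
Since $m\leq n-1$, the law of $I$ is therefore a convex combination of laws of the following kind: $J$ is a fixed non-empty set, and $I=J\setminus\{j\}$ with probability $r_j/B_J$, where $B_J=\sum_{i\in J}r_i$. It suffices to prove the claim for these laws.

If $k\notin J$ or $J=\{k\}$, then $w_k=0$ and $\Phi_k\geq r_ky^2$. In the remaining case, the inequality
\[\frac1B\Big(\sum_jr_jd_j\Big)^2\leq\frac1{B_J}\Big(\sum_{j\in J}r_jd_j\Big)^2+\sum_{j\notin J}r_jd_j^2\]
allows us to discard the indices outside $J$. By homogeneity we may assume $B_J=1$. Put
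\[q=r_k,\qquad w=w_k=1-q,\qquad d=d_k,\qquad e=\frac1w\sum_{j\in J\setminus\{k\}}r_jd_j.\]
For $j\in J\setminus\{k\}$ we have $u_{jk}=q$. Also,
\[\operatorname{Var}Y_k=\sum_{j\in J}r_jd_j^2-(qd+we)^2.\]
By Jensen's inequality, the sums of $r_jd_j^2$ and of $r_j\xi_j^2$ over $J\setminus\{k\}$ are at least $we^2$ and $w(y+e)^2$, respectively. Substituting $\xi_k=y+d$, we find
\begin{align*}
\Phi_k&\geq q(qy^2+wd^2-2wyd)+q(qd^2+we^2)\\
&\qquad+2w^2e^2+2qw(y+e)^2-(qd+we)^2\\
&=q^2y^2+qw\big((d-y-e)^2+(y+e)^2\big)+we^2.
\end{align*}
This proves the claim, and hence the inequality. If $\mathcal{G}=0$, the claim gives $\nabla F=0$. Then $\mathcal{G}=FG$, so $\nabla A=0$.
\end{proof}

\begin{theorem}\label{thm:mono}
Let $2\leq m\leq n-1$ and $p=\frac{n-m}{m-1}$. Along flow (\ref{e:flow}), the integral
\[\mathcal{E}=\int_{\partial K_t}Z^pF\,d\mu\]
satisfies
\[\frac{d\mathcal{E}}{dt}\leq-p\min\{p,1\}\int_{\partial K_t}Z^{p-1}F\,\mathcal{G}\,d\mu\leq0.\]
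\end{theorem}
\begin{proof}
For every smooth $\phi$ we have
\[\int\big(F\Box\phi+2\langle\nabla F,\nabla\phi\rangle_F+\phi\Box F\big)\,d\mu=0.\]
Taking $\phi=Z^p$ and using (\ref{e:evF}) and (\ref{e:evZ}), we get
\begin{align*}
\frac{d\mathcal{E}}{dt}={}&\int Z^pF\Big(\frac{pn(P-F)}{B}+Q-FH\Big)d\mu\\
&-p\int Z^{p-1}F\Big(\mathcal{G}+(p-1)\frac{|\nabla Z|_F^2}{Z}\Big)d\mu.
\end{align*}
By Lemma \ref{lem:key}, the second bracket is at least $\min\{p,1\}\mathcal{G}$. Newton's inequalities give $(k+1)\sigma_{k+1}\geq n(n-k)\sigma_k/B$. So by (\ref{e:PQ}) the first bracket is at most
\[\frac nB\sum_{k=0}^mc_k\sigma_k\big(p(k-1)-(n-k)\big).\]
The last factor increases with $k$ and vanishes at $k=m$.
\end{proof}

\section{Convergence to a round point}
We now allow all $1\leq m\leq n$, and we place the origin at the point to which $K_t$ shrinks.

\begin{lemma}\label{lem:ecc}
We have $D\leq C\rho$ on $[0,T)$. If $m=n$, then moreover $\mathcal{F}(K_t)\to0$.
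\end{lemma}
\begin{proof}
\emph{The case $m<n$.} We first show that
\begin{equation}\label{e:Ln}
\int\sigma_m^{n/m}\,d\mu\leq C.
\end{equation}
Since $\sigma_m^{1/m}B\geq1$, we have $Z\geq\sigma_m^{1-1/m}$. For $m\geq2$ this gives $Z^pF\geq\sigma_m^{n/m}$, and (\ref{e:Ln}) follows from Theorem \ref{thm:mono}. For $m=1$ we have $P\leq F$, so $\max Z$ is non-increasing by (\ref{e:evZ}) and Lemma \ref{lem:key}. Then $HB\leq C$ and $H^n\leq C\mathcal{K}$, which again gives (\ref{e:Ln}).

Let $l=n-m$, so that $1\leq l\leq n-1$. Let $a_1\geq\dots\geq a_{n+1}$ be the semi-axes of the John ellipsoid of $K_t$. The $j$-th intrinsic volume of $K_t$ is comparable to $a_1\cdots a_j$. Up to constant factors, the integrals of $\sigma_m$, $h\sigma_m$, $1$ and $h$ over $\partial K_t$ are the intrinsic volumes of orders $l$, $l+1$, $n$ and $n+1$.

H\"older's inequality and (\ref{e:Ln}) give $\int\sigma_m\,d\mu\leq C(\int d\mu)^{l/n}$. Hence
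\[\frac{a_1}{a_n}\leq\prod_{i\leq l<j\leq n}\frac{a_i}{a_j}=\frac{(a_1\cdots a_l)^n}{(a_1\cdots a_n)^l}\leq C.\]
In the same way, since $0\leq h\leq D$,
\[D^{\frac ln-1}\int h\sigma_m\,d\mu\leq\int h^{\frac ln}\sigma_m\,d\mu\leq C\Big(\int h\,d\mu\Big)^{\frac ln}.\]
Because $a_1,\dots,a_n$ are comparable, this reads $a_1^{l+l/n}\leq C(a_1^na_{n+1})^{l/n}$. Thus $a_1\leq Ca_{n+1}$.

\emph{The case $m=n$.} Put $\varepsilon(t)=|\mathbb{S}^n|^{-1}\int(F-\mathcal{K})\,d\mu$. It is a non-negative combination of intrinsic volumes of positive order, so (\ref{e:crude}) gives
\[0\leq\varepsilon\leq CD\leq C\tau^{\frac1{2n+2}}.\]
Also $v'=-(n+1)(1+\varepsilon)$, so $v$ is comparable to $\tau$. Measure $h$ from the entropy point of $K_t$ and set
\[\chi(t)=\avg(h/\mathcal{K})\,\avg(\mathcal{K}/h)-1\geq0.\]
Note that $\avg(h/\mathcal{K})=v$. The entropy point of $K_t$ is admissible in the definition of $\mathcal F$ at all earlier times. Hence the upper left derivative of $\mathcal{F}(K_t)$ is at most
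\[-\avg\frac Fh+\frac{1+\varepsilon}{v}\leq\frac{\varepsilon-\chi}{v}.\]
On $[0,T)$ the function $\varepsilon/v$ is integrable and $1/v$ is not. Since $\mathcal{F}\geq0$, it follows that $\mathcal{F}(K_t)$ has a finite limit, and that $\chi(t_j)\to0$ for some sequence $t_j\to T$.

Testing the entropy with the midpoint of a diameter gives $D\leq Ce^{\mathcal{F}}v^{1/(n+1)}$. As $v\leq CD^n\rho$, we obtain $D\leq C\rho$.

Translate $K_{t_j}$ so that its entropy point is the origin, and dilate it so that $v=1$. A subsequence converges to a convex body $L$. The functions $f_j=h/\mathcal{K}$ satisfy $\avg f_j=1$ and $\avg(f_j^{1/2}-f_j^{-1/2})^2=\chi(t_j)$. Thus $f_j\to1$ in $L^1$. By the weak continuity of surface area measures, $h_L\,dS_L$ is the spherical Lebesgue measure. Fatou's lemma and the continuity of $\mathcal F$ give $\avg\log h_L\geq\mathcal{F}(L)$. So the origin is interior to $L$ by (\textbf{a}). Caffarelli's regularity theory \cite{Ca1,Ca2} now shows that $L$ is smooth and strictly convex, and $L$ is a ball by (\textbf{b}). Therefore the limit of $\mathcal{F}(K_t)$ is zero.
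\end{proof}

A ball containing $K_t$ cannot vanish before time $T$. Together with Lemma \ref{lem:ecc} and (\ref{e:crude}), this shows that $\rho$ and $D$ are comparable to $\tau^{1/(m+1)}$. Applying (\ref{e:upper}) with $t_0=t-\tau$, we get
\begin{equation}\label{e:typeI}
F\leq C\tau^{-\frac m{m+1}}.
\end{equation}
If $m<n$, then (\ref{e:evZ}) and Lemma \ref{lem:key} give $\frac d{dt}\max Z\leq n(m-1)\max F^2$, whence
\begin{equation}\label{e:Zbound}
Z\leq C\tau^{-\frac{m-1}{m+1}}.
\end{equation}
A lower bound for $F$ is still missing. We obtain it by first identifying the limit shape. For $\lambda>0$ and $t<0$ put
\[K^\lambda_t=\lambda^{-1}K_{T+\lambda^{m+1}t},\qquad R(t)=\Big((m+1)\binom nm|t|\Big)^{\frac1{m+1}}.\]
The bodies $K^\lambda_t$ move with speed $\sum_kc_k\lambda^{m-k}\sigma_k$, which tends to $\sigma_m$ as $\lambda\to0$. Estimates (\ref{e:lower}), (\ref{e:typeI}) and (\ref{e:Zbound}), as well as the integral $\mathcal{E}$, are invariant under this rescaling.

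\begin{lemma}\label{lem:haus}
As $\lambda\to0$, $K^\lambda_t$ tends in the Hausdorff distance to the ball of radius $R(t)$ centered at the origin.
\end{lemma}
\begin{proof}
By (\ref{e:typeI}), the support functions are locally uniformly Lipschitz on $\mathbb{S}^n\times(-\infty,0)$. Let $h$ be their limit along a sequence $\lambda\to0$, and let $L_t$ be the body with support function $h(\cdot,t)$. It contains the origin, and its inradius and diameter are comparable to $|t|^{1/(m+1)}$. We must show that $h=R$.

\emph{The case $m=1$.} The rescaled curvatures are bounded on compact time intervals, and $HB\leq C$. As radial graphs about an incenter, the hypersurfaces solve uniformly parabolic quasilinear equations, so they converge smoothly. The limit is a pinched ancient mean curvature flow, and (\textbf{c}) applies.

\emph{The case $m=n$.} By Lemma \ref{lem:ecc} and (\textbf{a}), each $L_t$ is a ball. Compare $K^\lambda_t$ with slightly smaller and slightly larger balls concentric with $L_{t_0}$. This shows that $L_t$, $t\geq t_0$, is a spherical solution of the Gauss curvature flow. It shrinks to the origin at time zero, so $h=R$.

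\emph{The case $2\leq m\leq n-1$.} Consider the open set
\[\mathcal{U}=\{(z,t):h(z,t')>h(z,t)\text{ for some }t'<t\}.\]
On a compact subset of $\mathcal{U}$, (\ref{e:lower}) bounds the rescaled speed from below. Then (\ref{e:Zbound}) bounds the rescaled curvatures from below, and (\ref{e:typeI}) bounds them from above. So the convergence is smooth on $\mathcal{U}$, and there $h$ solves the flow with speed $\sigma_m$.

Since $\mathcal{E}$ is monotone and non-negative, its decrease over any compact interval of rescaled time tends to zero. By Theorem \ref{thm:mono}, the limit has $\mathcal{G}=0$ on $\mathcal{U}$. Hence $\nabla A=0$ there, by Lemma \ref{lem:key}. The Ricci identity gives $\kappa_i\kappa_j(\kappa_i-\kappa_j)=0$, so all these points are umbilic.

Thus, locally in $\mathcal{U}$, $h=\langle x(t),z\rangle+\varrho(t)$. The flow equation shows that $x$ and $\varrho^{m+1}-R^{m+1}$ are locally constant on $\mathcal{U}$. If $(z,t)\in\mathcal{U}$, then $\{z\}\times[t,0)\subset\mathcal{U}$, and along this segment the boundary point $x+\varrho z$ tends to the origin. As this holds for an open set of $z$, we get $x=0$ and $\varrho=R$. So $h=R$ on $\mathcal{U}$.

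For fixed $z$, the function $h(z,\cdot)$ is continuous and non-increasing, it tends to zero, and it is constant until $(z,t)$ enters $\mathcal{U}$. Therefore
\[h(z,t)=\min\{g(z),R(t)\},\qquad g(z):=\sup_th(z,t)\in[0,\infty].\]
Let $z$ be a point of differentiability of $h(\cdot,t)$. If $h(z,t)$ equals $0$ or $R(t)$, then $z$ is an extremum and $\bar\nabla h(z,t)=0$. Otherwise choose $t'>t$ with $R(t')=g(z)$. Then $h(\cdot,t')$ is maximal at $z$, so $R(t')z\in L_{t'}\subset L_t$. This point lies on the supporting plane of $L_t$ with normal $z$, and again $\bar\nabla h(z,t)=0$.

Being Lipschitz, $h(\cdot,t)$ is therefore constant on $\mathbb{S}^n$. This constant tends to infinity as $t\to-\infty$. Hence $g\equiv\infty$ and $h=R$.
\end{proof}

\begin{thmmain}[Round points]
Let $n\geq2$, and let $F$ be any speed of the form (\ref{e:speed}). Suppose that $K_0\subset\mathbb{R}^{n+1}$ is a smooth, strictly convex body, or that $c_1>0$ and $K_0$ is any convex body. Then the solution of (\ref{e:flow}) is smooth and strictly convex for $0<t<T<\infty$, and it shrinks to a point $x_T$ as $t\to T$. The hypersurfaces
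\[\Big((m+1)\binom nm(T-t)\Big)^{-\frac1{m+1}}(\partial K_t-x_T)\]
converge in $C^\infty$ to the unit sphere.
\end{thmmain}
\begin{proof}
By Lemma \ref{lem:rough}, we may assume that $K_0$ is smooth and strictly convex. Lemma \ref{lem:basic} gives the contraction to a point, and Lemma \ref{lem:haus} gives convergence in the Hausdorff distance. Combining Lemma \ref{lem:haus} with (\ref{e:lower}) for $t_0=t-\tau$, we obtain
\[F\geq C^{-1}\tau^{-\frac m{m+1}}.\]
We claim that $\beta:=\tau^{-1/(m+1)}\max B$ is bounded. For $m<n$ this follows from (\ref{e:Zbound}). For $m=n$, Lemma \ref{lem:super} gives $F\leq C\mathcal{K}$, and
\[Q\geq\mathcal{K}H\geq\mathcal{K}\,(\mathcal{K}B/n)^{\frac1{n-1}}.\]
So (\ref{e:evB}) and (\ref{e:typeI}) yield
\[\tau\beta'\leq\frac{\beta}{n+1}-C^{-1}\beta^{\frac n{n-1}}+C,\]
and the claim follows.

Thus the normalized principal curvatures are bounded below. They are bounded above by (\ref{e:typeI}). The regularity estimate turns the Hausdorff convergence into smooth convergence.
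\end{proof}

\section{A stone abraded by copies of itself}
Let $n=2$. We now take the speed (\ref{e:bloore}) with
\begin{equation}\label{e:self}
b(t)=\avg h(\cdot,t),\qquad c(t)=\frac{|\partial K_t|}{4\pi}=\avg\Big(h^2-\frac12|\bar\nabla h|^2\Big).
\end{equation}
The non-local terms are of lower order, so a unique solution exists for a short time. The coefficients decrease in time. Hence $(\partial_t-\Box)F\leq QF$, while the equations for $h$ and $B$ are unchanged. Moreover, $b$ and $c$ are bounded below as long as the inradius is. The proofs of Lemma \ref{lem:super} and of (\ref{e:upper}) therefore apply, and they show as before that the solution stays smooth and strictly convex until it shrinks to a point.

\begin{thmmain}[Failure of rounding]
Let $K_0=\{\delta_0x_1^2+x_2^2+x_3^2\leq1\}$ with $\delta_0>0$ sufficiently small, and let $K_t$ move with the speed given by (\ref{e:bloore}) and (\ref{e:self}). Denote by $2\ell(t)$ the length of $K_t$ along the $x_1$-axis and by $a(t)$ the radius of its equator. Then, up to absolute constant factors, $\ell/a$ is comparable to $\delta_0^{-1/2}+\log(1/a)$. In particular, $\ell/a\to\infty$ as $K_t$ shrinks to a point.
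\end{thmmain}
\begin{proof}
The symmetries of $K_0$ are preserved. Let $f(x,t)$, $|x|\leq\ell$, be the even, concave profile of $K_t$, so that $a=f(0,t)$. Put $q=-f_x$ and $W=\sqrt{1+q^2}$. The principal curvatures are $q_x/W^3$ and $1/(fW)$, so
\begin{equation}\label{e:profile}
f_t=-W-\frac bf-\Big(\frac b{W^2}+\frac c{fW^3}\Big)q_x.
\end{equation}
Comparison with segments and with a cylinder gives $\frac12\max\{a,\ell\}\leq b\leq a+\ell$ and $c\leq a\ell+a^2/2$. Hence
\[\epsilon:=\frac ab\leq2,\qquad\gamma:=\frac c{ab}\leq3.\]

Introduce a new time $s$ by $ds=ba^{-2}dt$, $s(0)=0$, and set
\[\delta=\delta_0e^sa,\qquad\zeta=\frac{\sqrt\delta\,x}{a},\qquad U(\zeta,s)=\frac q{\sqrt\delta},\qquad\hat f=\frac fa=1-\int_0^\zeta U.\]
At $x=0$, equation (\ref{e:profile}) gives $\partial_s\log a=-1-\eta$ and $\partial_s\log\delta=-\eta$, where
\[\eta=\epsilon+(1+\gamma)\delta U_\zeta(0,s)\geq\epsilon.\]
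Differentiating (\ref{e:profile}) and writing $N=W^{-2}+\gamma\hat f^{-1}W^{-3}$, we obtain
\begin{align}
U_s&=\delta(NU_\zeta)_\zeta+\frac{\delta\epsilon}WUU_\zeta+\frac U{\hat f^2}-\zeta U_\zeta+\frac\eta2(U-\zeta U_\zeta),\label{e:U}\\
N_\zeta&=\frac{\gamma U}{\hat f^2W^3}-\Big(\frac2{W^4}+\frac{3\gamma}{\hat fW^5}\Big)\delta UU_\zeta.\notag
\end{align}
Initially $U=\zeta/\sqrt{1-\zeta^2}$. We will apply the maximum principle on $\zeta\geq 0$ to quotients of $U$ by odd functions. These quotients are smooth and even, and at $\zeta=0$ the inequalities below hold after dividing by $\zeta$ and passing to the limit.

\emph{Lower bound for $U$.} Since $U\to\infty$ at the tip, $U/\zeta$ attains its minimum $\theta(s)$, and $\theta(0)=1$. At a minimum point, $\zeta U_\zeta=U$ and $U_{\zeta\zeta}\geq0$. If $\theta\leq1$, then (\ref{e:U}) gives
\[U_s\geq U\big((1-11\delta^2)\hat f^{-2}-1\big)\geq-11\delta^2U.\]
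So $\theta\geq\exp(-11\int_0^s\delta^2)$. As long as $\theta\geq\frac12$, we have $\hat f\leq1-\zeta^2/4$. Then $\ell\leq2a/\sqrt\delta$, $\epsilon\geq\sqrt\delta/3$ and $\delta_s\leq-\delta^{3/2}/3$, so that $\int_0^s\delta\leq6\sqrt{\delta_0}$. For small $\delta_0$, the minimum $\theta$ therefore never reaches $\frac12$, and at all times
\begin{equation}\label{e:self1}
\frac\ell a\leq\frac2{\sqrt\delta},\qquad\eta\geq\frac{\sqrt\delta}3,\qquad\int_0^s\delta\leq6\sqrt{\delta_0}.
\end{equation}

\emph{Upper bound for $U$.} Fix the absolute constants
\[s_0=\frac1{300},\qquad M=\frac1{e^{s_0/2}-1},\qquad\Lambda=10e^{10M},\qquad\zeta_0=\sqrt{10M/\Lambda},\]
and let $\phi=\zeta e^{\Lambda\zeta^2}$. Then $\zeta_0<\frac1{10}$ and $\zeta_0\phi(\zeta_0)=M$. Let $\Theta(s)$ be the maximum of $U/\phi$ on $[0,\zeta_0]$, so that $\Theta(0)=1$. We work on a maximal interval on which $\Theta\leq2$. There, for $0\leq\zeta\leq\zeta_0$,
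\[1-\hat f\leq\frac{e^{\Lambda\zeta^2}-1}{\Lambda}\leq\frac1{10}\min\{1,\Lambda\zeta^2\}.\]
In particular, $\hat f^{-2}\leq1+2\Lambda\zeta^2=\zeta\phi'/\phi$. If $\Theta$ is attained in $[0,\zeta_0)$, then $U_\zeta=\Theta\phi'$ and $U_{\zeta\zeta}\leq\Theta\phi''$ at that point. The last three terms of (\ref{e:U}) then have a non-positive sum, and hence $U_s\leq C\delta U$ with an absolute constant $C$.

It remains to control the endpoint $\zeta_0$, which corresponds to $x_0(s)=\zeta_0a/\sqrt\delta$. Note that $\partial_s\log x_0\leq-1$. We claim that
\begin{equation}\label{e:room}
\ell(s)\geq e^{s_0/2}x_0(s).
\end{equation}
Let $s\geq s_0$, $s'=s-s_0$ and $a'=a(s')$. At time $s'$, the body contains the ball of radius $a'/2$ centered at the point $x_0(s')-a'$ of the axis. Let this ball move with the same coefficients $b$ and $c$. While its radius $\varrho$ is at least $a'/4$,
\[-\varrho_s=\frac{a^2}b+\frac{2a^2}\varrho+\frac{\gamma a^3}{\varrho^2}\leq58a'.\]
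So the ball still exists at time $s$, and
\[\ell(s)\geq x_0(s')-a'\geq e^{s_0}x_0(s)\big(1-\sqrt{\delta_0}/\zeta_0\big).\]
This gives (\ref{e:room}) when $\delta_0$ is small. For $s<s_0$, use instead the ball of radius $\frac12$ centered at $2x_0(0)$, which lies in $K_0$.

By concavity and (\ref{e:room}), $q(x_0)\leq a/(\ell-x_0)\leq Ma/x_0$. In other words, $U(\zeta_0,s)\leq\phi(\zeta_0)$. The maximum principle and (\ref{e:self1}) now give $\Theta\leq\exp(6C\sqrt{\delta_0})<2$. Hence $\Theta<2$ at all times.

\emph{Conclusion.} By (\ref{e:self1}) and (\ref{e:room}), $\ell/a$ is comparable to $\delta^{-1/2}$. Also $\eta\leq2a/\ell+8\delta$, so $\eta$ is comparable to $\sqrt\delta$. Therefore $\partial_s\delta^{-1/2}=\frac12\eta\delta^{-1/2}$ and $\partial_s\log(1/a)=1+\eta$ are both comparable to $1$. This proves the theorem.
\end{proof}

\begin{remark}
Several ingredients have precedents. The product of the speed and the sum of the radii of curvature was used in \cite{BCD} to classify self-similar solutions. An entropy approach to the intermediate speeds $\sigma_m$ was first given in \cite{LWZZ}. For $F=\sigma_m$ the convergence theorem is theirs, our integral $\mathcal{E}$ may well be equivalent to their entropy, and we claim no novelty in that case. The proof of (\ref{e:upper}) is Tso's argument \cite{Ts}, and (\ref{e:lower}) adapts an estimate used by Andrews and McCoy \cite{AM}, which goes back to Smoczyk. An almost monotone entropy was used by Chen and Huang \cite{CH} for the Gauss curvature flow in space forms.
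\end{remark}

\end{document}
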